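\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,a4wide}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lem}{Lemma}
\newtheorem{coro}{Corollary}
\newtheorem{defi}{Definition}
\newtheorem{claim}{Claim}
\newenvironment{demo}{\medbreak\noindent{\sc Proof :}}{\hfill$\square$\medbreak}
\newenvironment{demof}[1]{\medbreak\noindent{\sc Proof of {#1} :}}{\hfill$\square$\medbreak}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathcal{C}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\poly}{\operatorname{poly}}
\newcommand{\adh}{\operatorname{adh}}
\newcommand{\step}[1]{\medbreak\noindent\fbox{\emph{#1}}\par\nobreak\smallskip}

\begin{document}

\title{Sharp Bounds in Gromov's Algebraic Lemma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\noindent\textbf{Abstract :} The Algebraic Lemma covers a compact semi-algebraic subset of $[0,1]^d$ of dimension $l$ by a bounded number of maps of $C^r$ norm at most $1$. We find the exact order of growth of this number in two of its parameters. In the smoothness it is $(r\log r)^{\min(l,d-1)}$, where the known bound was $r^{2l}$. In the number $s$ of defining polynomials it is $s^d$. Along the way we cover an arrangement of $s$ hypersurfaces of bounded degree in $\R^d$ by $s^d(\log\log s)^{O(1)}$ sets of bounded degree.

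\section{Introduction}

The Algebraic Lemma of Y. Yomdin and M. Gromov \cite{Yom},\cite{Gr} was proved in full by D. Burguet \cite{Bur} and by J. Pila and A. Wilkie \cite{PW}. Its quantitative applications, to entropy and to rational points, depend on the number of maps that it requires. We study this number.

A set has \emph{type} $(s,\delta)$ if it is a Boolean combination of sign conditions on $s$ polynomials of degree at most $\delta$. We write $\poly_d(x)$ for a quantity bounded by $C_dx^{C_d}$, and we put
$$L_d(s)=(\log\log 16s)^{d(d+3)/2},\qquad
\|\phi\|_r=\max_{|\beta|\le r}\|\partial^\beta\phi\|_\infty,\qquad
\|\phi\|_r^*=\max_{|\beta|\le r}\frac{\|\partial^\beta\phi\|_\infty}{\beta!}.$$
The first norm is that of \cite{Bur}, the second that of \cite{BN}. Throughout, $r\ge2$ and $m=\min(l,d-1)$.

\begin{theo}\label{main}
Let $A\subset[0,1]^d$ be a compact set of type $(s,\delta)$ and dimension $l$. There are Nash maps $\phi_1,\dots,\phi_N:[0,1]^l\to A$ whose images cover $A$, such that :
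\begin{itemize}
\item $\|\phi_i\|_r\le1$ ;
\item $N\le\poly_d(\delta)\,s^dL_d(s)\,(r\log r)^m$ ;
\item $\deg(\phi_i)\le\poly_d(\delta r)$, independently of $s$.
\end{itemize}
If one asks only for $\|\phi_i\|_r^*\le1$, then $(r\log r)^m$ may be replaced by $(\log r)^m$.
\end{theo}

For fixed $r$ the factor $L_d(s)$ can be removed, and the leading term is then optimal in $\delta$ too.

\begin{theo}\label{fixedr}
The same set $A$ is the union of the images of
$$N\le C_d\,(s\delta)^d+C_{d,r}\poly_d(\delta)\,s^{d-1/(2r)}$$
semi-algebraic $C^r$ maps $\phi_i:[0,1]^l\to A$ with $\|\phi_i\|_r\le1$ and $\deg(\phi_i)\le\poly_d(s\delta r)$. In particular $N\le2C_d(s\delta)^d$ as soon as $s\ge s_0(d,\delta,r)$.
\end{theo}

The matching lower bounds hold for all continuous maps $[0,1]^l\to A$ which are $C^r$ in the open cube, semi-algebraic or not.

\begin{theo}\label{lower}
Let $d\ge2$ and $1\le l\le d$. There are $c_d>0$ and $r_d$ such that :
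\begin{enumerate}
\item for $s\ge2d$ and $\delta\ge1$, some compact $A\subset[0,1]^d$ of type $(s,\delta)$ and dimension $l$ needs at least $c_d(s\delta)^d$ maps ;
\item for $r\ge r_d$, some compact $A\subset[0,1]^d$ of type $(4d,2d-1)$ and dimension $l$ needs at least $c_d(r\log r)^m$ maps with $\|\phi\|_r\le1$, and at least $c_d(\log r)^m$ maps with $\|\phi\|_r^*\le1$.
\end{enumerate}
\end{theo}

R. Cluckers, J. Pila and A. Wilkie \cite{CPW} obtained bounds polynomial in $r$. The best general bound so far is due to G. Binyamini and D. Novikov \cite{BN}. It is $\poly_d(s\delta)\,r^l$ for $\|.\|_r^*$, hence $\poly_d(s\delta)\,r^{2l}$ for $\|.\|_r$, with an unspecified exponent of $s\delta$. The recent extension by O. Carmon \cite{Car} has the same factor $r^l$. For a plane algebraic curve, G. Binyamini, R. Cluckers and D. Novikov \cite{BCN} reached $\delta^2\poly(r)$.

The dependence on $s$ in our results comes from the following statement on arrangements.

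\begin{theo}\label{cells}
Given $s$ polynomials of degree at most $\delta$, one can cover $\R^d$ by $\poly_d(\delta)\,s^dL_d(s)$ semi-algebraic sets of degree $\poly_d(\delta)$, on each of which all the polynomials have constant sign.
\end{theo}

For fixed $\delta$ and $d\ge4$, the vertical decomposition \cite{CEGS},\cite{Kol} gives $O(s^{2d-4+\varepsilon})$ such sets, and therefore the same exponent in the Algebraic Lemma; see \cite{AES} for recent work. Our sets may overlap, as do the cells considered in \cite{CGS},\cite{And}. Thus Theorem \ref{cells} gives the optimal exponent $d$ for coverings, but not for partitions.

One may hope for the single bound $C_d(s\delta)^d(r\log r)^m$. We do not prove it. The factor $L_d(s)$ remains when $r$ and $s$ grow together, and the exponent of $\delta$ remains unspecified when $s$ is small.

Parts 2, 3 and 4 contain the tools. The one deep result that we borrow is the theory of complex cells of \cite{BN}. In part 5 we reduce the upper bounds to two propositions and prove the lower bounds. Part 6 treats dimension $1$, and the two propositions are proved in parts 7 and 8. There are three main points :
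\begin{itemize}
\item we replace the substitution $x=t^r$, used in \cite{CPW},\cite{BN}, by $x=t^q$ for $q=1,2,4,\dots$, each on its own range of scales;
\item among the hypersurfaces close to a point, we select one from which the others are seen at few scales, so that a new coordinate costs about $s$ choices instead of $s^2$;
\item we concatenate many small maps into a single one.
\end{itemize}

\section{Semi-algebraic sets and maps}

\begin{defi}
The \underline{degree} of a semi-algebraic set is the least $\delta\ge1$ for which it has type $(\delta,\delta)$. The degree of a semi-algebraic map, continuous or not, is that of its graph. A \underline{Nash map} on a closed cube is a semi-algebraic map which extends analytically to a neighbourhood of the cube.
\end{defi}

The next two results are classical \cite[Chapters 7 and 11]{BPR}. By the first, our degree and the one used in \cite{Bur} are polynomially bounded by each other in fixed dimension.

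\begin{prop}\label{signs}
The sets defined by the sign vectors of $s$ polynomials of degree at most $\delta$ on $\R^n$ have altogether at most $C_n(s\delta)^n$ connected components.
\end{prop}

\begin{prop}\label{cyl} (cylindrical decomposition)
Consider at most $\delta$ subsets of $\R^n\times\R$ of degree at most $\delta$. There is a partition of $\R^n$ into sets $B$, with continuous functions $\xi_1<\dots<\xi_q$ on each $B$, such that every given subset is a union of graphs of these functions and of bands delimited by them. The number and the degrees of the sets $B$ and of the functions are $\poly_n(\delta)$.
\end{prop}

\section{Reparametrizations and complex cells}

\begin{lem}\label{linear}
Let $\phi:[0,1]^l\to[0,1]^d$ satisfy $\|\partial^\beta\phi\|_\infty\le K^{|\beta|}\beta!$ for $|\beta|\le r$, with $K\in\mathbb N^*$. Its image is covered by $K^l$ affine reparametrizations of $\phi$ with $\|.\|_r^*\le1$, and by $(Kr)^l$ with $\|.\|_r\le1$.
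\end{lem}

\begin{demo} Cut the cube into equal cubes, and use $\beta!\le r^{|\beta|}$.
\end{demo}

\begin{lem}\label{concat} (concatenation)
Let $1\le l\le d$, and let $\phi_1,\dots,\phi_k:[0,1]^l\to\R^d$ be Nash maps of degree at most $D$, whose derivatives of orders $1,\dots,r$ are bounded by $\varepsilon$. Assume that consecutive images meet. Then the union of the images is the image of one $C^r$ map on $[0,1]^l$, of degree $\poly_d(kDr)$, whose derivatives of orders $1,\dots,r$ are bounded by $K_{d,r}k^r\varepsilon$.
\end{lem}

\begin{demo}
Let $\chi(t)=c\int_0^tu^r(1-u)^rdu$, with $\chi(1)=1$. Choose $p_i,q_i\in[0,1]^l$ with $\phi_i(q_i)=\phi_{i+1}(p_{i+1})$ for $i<k$. For $(t,y)\in[0,1]\times[0,1]^{l-1}$, compose $\phi_i$ with each of the three maps
$$(1-\chi(t))p_i+\chi(t)(0,y),\qquad(\chi(t),y),\qquad(1-\chi(t))(1,y)+\chi(t)q_i.$$
Place the resulting $3k$ maps side by side on $[0,3k]\times[0,1]^{l-1}$. On a common face their values agree, and their derivatives of order at most $r$ involving $t$ vanish. So they form a $C^r$ map with the required image. Rescale $t$ and apply the chain rule.
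\end{demo}

We now recall what we need from \cite{BN}.

\begin{defi}
A \underline{complex cell} $\C\subset\mathbb C^n$ is defined by one condition on each coordinate, of one of the forms
$$z_j=0,\qquad|z_j|<|\rho_j^+|,\qquad0<|z_j|<|\rho_j^+|,\qquad|\rho_j^-|<|z_j|<|\rho_j^+|.$$
The \underline{radii} $\rho_j^\pm$ are bounded holomorphic functions without zeros, with $|\rho_j^-|<|\rho_j^+|$, on the cell defined by the first $j-1$ conditions. The cell is \underline{real} if the radii are real at real points. Then $\R_+\C$ is the set of its real points with $z_j>0$ for every $j$ not of the first form.

For $\theta\in]0,1[^n$, the \underline{extension} $\C^\theta$ has radii $\theta_j\rho_j^-$ and $\rho_j^+/\theta_j$. It is defined when the $\rho_j^\pm$ continue to the extended bases with the properties above. One writes $\C^{\{\sigma\}}$ when $\sigma=2\pi\theta_j/(1-\theta_j^2)$ for discs, and $\sigma=\pi^2/(2|\log\theta_j|)$ for punctured discs and annuli.
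\end{defi}

\begin{prop}\label{bn} (\cite[Corollary 34 and the monomialization lemma]{BN})
\begin{enumerate}
\item Let $A\subset]0,1[^n$ have degree at most $\delta$ and let $0<\sigma<1$. There are $\poly_n(\delta/\sigma)$ real cells $\C$ and holomorphic maps $f$ from $\C^{\{\sigma\}}$ to the polydisc of radius $2$, with finite fibres, such that $f(\R_+\C^{\{\sigma\}})\subset A$ and the sets $f(\R_+\C)$ cover $A$. The maps and the radii are algebraic of degree $\poly_n(\delta)$, independently of $\sigma$.
\item Let $g$ be holomorphic without zeros on a cell $\C^{\{\sigma\}}\subset\mathbb C^n$, with $g$ and the radii algebraic of degree at most $\delta$. Then $g=z^\alpha U$, where $\alpha\in\mathbb Z^n$, $|\alpha|\le\poly_n(\delta)$, and $\log U(\C)$ has diameter at most $\poly_n(\delta)\,\sigma$.
\end{enumerate}
\end{prop}

\section{Tarski's Principle}

\begin{prop}\label{tarski} (\cite[Chapter 14]{BPR})
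A prenex formula in $n$ real variables, involving at most $\delta$ polynomials of degree at most $\delta$, defines a set of degree $\poly_n(\delta)$.
\end{prop}

So a bounded number of closures, compositions, arithmetic operations and comparisons keeps degrees polynomially bounded. We use this without comment. With Proposition \ref{signs} we get :

\begin{coro}\label{vectors}
A family of $s$ functions $\R^n\to\R$ of degree at most $\delta$ has at most $\poly_n(\delta)s^n$ sign vectors.
\end{coro}

The next lemma is a weak form of the preparation theorem of \cite{Par},\cite{LR}, for which polynomial bounds are given in \cite{BN},\cite{Car}. We include a direct proof. The variables are $(x,y)\in\R^n\times\R$, and $0^0=1$.

\begin{lem}\label{prep}
Let $f:\R^{n+1}\to\R$ have degree at most $\delta$. There are an integer $D=\poly_n(\delta)$ and a family $\G$ of at most $D$ functions $\R^n\to\R$, of degree at most $D$, with the following property. On any set where $g(x)$ and $y-g(x)$ have constant sign for all $g\in\G$, one has
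\begin{equation}\label{eqprep}
f(x,y)=c(x)\,|y-g(x)|^\alpha e^{u(x,y)},\qquad|u|\le1/(4\delta),
\end{equation}
for some $c,g\in\G$ and some fraction $\alpha$ with numerator and denominator bounded by $D$. Moreover $y\ne g(x)$ on this set unless $\alpha=0$.
\end{lem}

\begin{demo}
Write the polynomials defining the graph of $f$ as $\sum_ba_b(x,y)T^b$. The real parts of the complex roots of those $a_b(x,\cdot)$ which are not identically zero form a set of degree $\poly_n(\delta)$, with finite fibres over $x$. By Proposition \ref{cyl} it lies in the union of the graphs of a nonempty family $\G_0$ of functions on $\R^n$, of cardinality and degrees $\poly_n(\delta)$. Here and below, partial functions are extended by $0$.

Fix $(x,y)$ with $f(x,y)\ne0$. This value is a root of a nonzero polynomial $\sum_ba_b(x,y)T^b$, since otherwise the graph would contain a vertical interval. At this root the largest term is at most $\delta$ times the next largest. Hence $|f|$ is within a factor $\delta$ of $|a_b/a_{b'}|^{1/(b'-b)}$, for some $b\ne b'$ with $a_ba_{b'}\ne0$ at $(x,y)$.

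Let $g\in\G_0$ minimize $|y-g(x)|$, and let $a$ be $a_b$ or $a_{b'}$. Every root $\zeta$ of $a(x,\cdot)$ satisfies $|y-g|\le|y-\zeta|$, hence $|y-g|+|g-\zeta|\le3|y-\zeta|$. Factoring $a(x,\cdot)$ gives
$$|a(x,y)|\le\sum_\nu\frac{|\partial_y^\nu a(x,g(x))|}{\nu!}\,|y-g(x)|^\nu\le3^\delta|a(x,y)|.$$
Replace $|a_b|$ and $|a_{b'}|$ by the largest terms of these sums; if $y=g(x)$, these are the terms $\nu=0$. We obtain the equality in (\ref{eqprep}) at the point $(x,y)$, with $|u|=O(\delta)$, and with $(c,g,\alpha)$ taken from a fixed list of cardinality and degrees $\poly_n(\delta)$.

Enlarge the list by multiplying each $c$ by the constants $e^{q/(4\delta)}$, for integers $|q|=O(\delta^2)$, and by adding $(0,0,0)$. For each triple, consider the set of points where (\ref{eqprep}) holds and where $y\ne g(x)$ unless $\alpha=0$. These sets have degree $\poly_n(\delta)$ and cover $\R^{n+1}$. Apply Proposition \ref{cyl} to them. Let $\G$ consist of the functions $c,g$ of the list, the functions $\xi_i$, and the indicator functions of the sets $B$. A set as in the statement then lies in a single graph or band.
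\end{demo}

\section{Proof of the Theorems}

The upper bounds rest on two independent propositions. The first governs the dependence on $r$.

\begin{prop}\label{smooth}
Let $A\subset[0,1]^d$ have degree at most $\delta$ and dimension at most $l\le d$. Then its closure $\adh(A)$ is the union of the images of $\poly_d(\delta)(\log r)^m$ Nash maps on $[0,1]^l$ with $\|.\|^*_r\le1$. It is also the union of the images of $\poly_d(\delta)(r\log r)^m$ such maps with $\|.\|_r\le1$. All these maps have degree $\poly_d(\delta r)$.
\end{prop}

The second governs the dependence on $s$. To allow an induction, it controls the sizes of the functions as well as their signs.

\begin{defi}
We write $f\approx_\eta h$ on a set $X$ if $f=\lambda he^u$ on $X$, with $\lambda\in\R$ a constant and $|u|\le\eta$. A set $X\subset\R^n$ is \underline{$(D,\eta)$-adapted} to $f_1,\dots,f_s$ if $\deg(X)\le D$ and there is a family $H$ of at most $D$ functions on $\R^n$, of degree at most $D$ and positive on $X$, such that each $f_j$ satisfies $f_j\approx_\eta h$ on $X$ for some $h\in H$.
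\end{defi}

Each $f_j$ has constant sign on an adapted set. Below, the cardinality of $H$ does not grow with $s$.

\begin{prop}\label{cover}
Let $f_1,\dots,f_s:\R^n\to\R$ have degree at most $\delta$. Then $\R^n$ is covered by at most $\poly_n(\delta)\,s^nL_n(s)$ sets which are $(\poly_n(\delta),1/\delta)$-adapted to $f_1,\dots,f_s$.
\end{prop}

\begin{demof}{Theorems \ref{cells} and \ref{main}}
Theorem \ref{cells} follows from Proposition \ref{cover} applied to the polynomials. Take those which define $A$. Each set of the covering is then contained in $A$ or disjoint from it. Apply Proposition \ref{smooth} to the sets contained in $A$. Their closures lie in $A$, which is compact.
\end{demof}

\begin{demof}{Theorem \ref{fixedr}}
For $l=0$ use Proposition \ref{signs}. Let $l\ge1$. Add the polynomials $x_i-j/s$, $0\le j\le s$, to those defining $A$, and apply Theorem \ref{cells} to these at most $3ds$ polynomials. A set $X\subset A$ of the covering is contained in every closed cube $K$ of the grid that it meets, and it meets at most $2^d$ of them. For each such $K$, dilate $K$ onto $[0,1]^d$, apply Proposition \ref{smooth} to the image of $X$, and contract back. In this way each $A\cap K$ is a union of images of Nash maps whose derivatives of orders $1,\dots,r$ are bounded by $1/s$. Their total number is
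$$N_0\le C_{d,r}\poly_d(\delta)s^dL_d(s).$$

Let $Z$ be a connected component of some $A\cap K$. It is a union of components of sign sets, so by Proposition \ref{signs} there are at most $C_d(s\delta)^d$ pairs $(K,Z)$. Let $N_Z$ be the number of maps attached to $K$ with image in $Z$. These images are compact and cover $Z$, so their intersection graph is connected. Going around a spanning tree, we list them all in a sequence of at most $2N_Z$ terms in which consecutive images meet.

Put $k=\lfloor(s/K_{d,r})^{1/r}\rfloor$. If $k=0$, then $s$ is bounded in terms of $d$ and $r$, and we keep the $N_0$ maps. Otherwise we cut each sequence into at most $1+2N_Z/k$ strings of at most $k$ terms. Lemma \ref{concat} turns each string into one map with $\|.\|_r\le1$. Hence $N\le C_d(s\delta)^d+2N_0/k$. We conclude with $L_d(s)\le C_{d,r}s^{1/(2r)}$.
\end{demof}

The second lower bound adapts to finite smoothness the hyperbolic obstruction to holomorphic parametrizations described in \cite[\S1.2]{BN}.

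\begin{demof}{Theorem \ref{lower}}
1. Let $P$ be a product of $2\lfloor s/2d\rfloor$ monic polynomials of degree $\delta$ in one variable, with all the roots of $P$ simple and in $]0,1[$. The set $\{P\le0\}^l\times\{P=0\}^{d-l}$ has type $(s,\delta)$ and at least $(\delta\lfloor s/2d\rfloor)^d$ connected components.

2. Put $n=2m+1$, $P(x,z)=z\prod_{i=1}^mx_i(1-x_i)$, and
$$Y=\{(x,z)\in[0,1]^m\times[0,1]:P(x,z)=e^{-r}\}\times\{0\}^{d-m-1}.$$
Take $A=Y$ if $l<d$, and the disjoint union $A=Y\cup[0,e^{-r}/2]^d$ if $l=d$. A continuous map from a cube to $A$ whose image meets $Y$ has its image in $Y$.

Let $\phi:[0,1]^l\to Y$ satisfy $\|\phi\|_r\le1$. Let $\gamma(\tau)$ be its restriction to a coordinate line, with $\tau=0$ an interior point of the cube. Let $T$ be the Taylor polynomial of order $r$ of $\gamma$ at $0$. Its coordinates satisfy $|T_i(\tau)|\le e^{|\tau|}$ on $\mathbb C$. The polynomial $P\circ T-e^{-r}$ vanishes to order at least $r+1$ at $0$, and is bounded by $2^{m+1}e^r$ on $|\tau|=r/n$. For $r>m+1$ the Schwarz lemma gives
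$$|P\circ T-e^{-r}|\le2^{m+1}e^{-2r}<e^{-r}\qquad\text{on }|\tau|\le r/(ne^3).$$
So $P\circ T$ has no zero on this disc, and $T_1,\dots,T_m$ omit the values $0$ and $1$ there.

By Landau's theorem \cite{Hem}, a holomorphic function $g$ on the unit disc which omits $0$ and $1$ satisfies $|g'(0)|\le2|g(0)|\,(|\log|g(0)||+5)$. Put $\Lambda(x)=\log(5+\log(1/x))$. It follows that the first derivatives of $\Lambda\circ\phi_i$ are bounded by $2ne^3/r$, where $\phi_1,\dots,\phi_m$ are the first $m$ coordinates of $\phi$. Hence the map $(\Lambda(x_1),\dots,\Lambda(x_m))$ sends the image of $\phi$ into a cube of side $2lne^3/r$.

On the other hand the projection of $Y$ to the coordinates $x$ contains $[2e^{-r/m},1/2]^m$. For $r$ large, the image of this set under the same map is a cube of side at least $\frac12\log r$. Comparing volumes gives $N\ge c_d(r\log r)^m$.

If only $\|\phi\|_r^*\le1$, apply the same argument to $\gamma(\tau/r)$. The small cubes then have side $2lne^3$, and $N\ge c_d(\log r)^m$.
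\end{demof}

\section{Two lemmas in dimension 1}

Fix $0<\kappa\le1$. For $0<a\le1$ put $\Omega(a)=\{x\in\mathbb C:a^2e^{-\kappa}<|x|<e^\kappa\}$, and let $\Omega(0)$ be the disc $|x|<e^\kappa$.

\begin{lem}\label{annulus}
Let $a\in[0,1]$. There are at most $3+\log_2r$ pairs $(q,J)$, with $1\le q\le2r$ an integer and $J\subset[0,1]$ a compact interval, such that :
\begin{itemize}
\item the union of the sets $\{t^q:t\in J\}$ is $[a,1]$ ;
\item for every bounded holomorphic $F$ on $\Omega(a)$, all $t\in J$ and all $k\le r$,
$$\Big|\frac{d^k}{dt^k}F(t^q)\Big|\le6\,\|F\|_\infty\,k!\,(16/\kappa)^k.$$
\end{itemize}
\end{lem}

\begin{demo}
Take the pair $(1,[\frac12,1])$, the pairs $(q,[\frac14,\frac12])$ for the powers of two $q=1,2,4,\dots$ less than $r$, and the pair $(q,[0,\frac12])$ for the first power of two $q\ge r$. Intersect each interval with $\{t^q\ge a\}$ and discard the empty ones. The first point is clear, and so is the second for $k=0$.

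For the first pair, the disc of radius $\kappa/4$ around $t$ lies in $\Omega(a)$, and Cauchy's estimate suffices.

For the other pairs we may assume $0<t\le\frac12$, by continuity. Put $\theta=(4t/3)^q\le2/3$. If $|t'-t|\le t/4$ and $x=t'^q$, then
$$|x|\le\theta,\qquad a^2/|x|\le t^{2q}(3t/4)^{-q}=\theta.$$
The Laurent coefficients of $F$ satisfy $|c_\nu|\le\|F\|_\infty$ and $|c_{-\nu}|\le a^{2\nu}\|F\|_\infty$ for $\nu\ge1$. So $|F(x)-c_0|\le6\theta\|F\|_\infty$. By Cauchy's estimate the $k$-th derivative is at most $6\|F\|_\infty k!\,\theta(4/t)^k$. If $t\ge\frac14$, then $\theta(4/t)^k\le16^k$. Otherwise $q\ge r\ge k$, and $\theta(4/t)^k\le(16/3)^k$.
\end{demo}

The second lemma is a metric version of Kraft's equality for binary trees. Let $G\subset\R$ be finite. For $g\in G$ and $R>0$, let $k(g,R)$ be the least number of intervals of the form $[a,12a]$ needed to cover $\{|g'-g|:g'\in G\}\,\cap\,]0,R]$. It counts the scales below $R$ at which $G$ is seen from $g$.

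\begin{lem}\label{kraft}
For all $g_0\in G$ and $R>0$,
$$\sum_{g\in G,\ |g-g_0|<R}2^{-k(g,R)/2}\ge\frac12.$$
\end{lem}

\begin{demo}
We use induction on the number of terms. Let $g_1$ be a point of $G$ farthest from $g_0$ among those at distance at most $R/2$, and let $\rho=|g_1-g_0|$. If $\rho=0$, then $k(g_0,R)\le1$ and we are done.

Otherwise let $I_0,I_1$ be the open intervals of radius $\rho/2$ around $g_0,g_1$. They are disjoint and contained in $]g_0-R,g_0+R[$, and each contains fewer points of $G$ than that interval. Let $g\in G\cap(I_0\cup I_1)$, and let $g'\in G$ satisfy $\rho/2<|g'-g|\le R$.
\begin{itemize}
\item If $\rho\ge R/6$, then $|g'-g|\ge R/12$.
\item If $\rho<R/6$, then either $|g'-g_0|\le\rho$ and $|g'-g|\le5\rho/2$, or $|g'-g_0|>R/2$ and $|g'-g|\ge R/4$.
\end{itemize}
So $|g'-g|\in[\rho/2,6\rho]\cup[R/12,R]$, and $k(g,R)\le k(g,\rho/2)+2$. By the induction hypothesis, each of $I_0$ and $I_1$ contributes at least $1/4$ to the sum.
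\end{demo}

\section{Proof of Proposition \ref{smooth}}

In this part $\poly$ stands for $\poly_d(\delta)$.

\step{From complex cells to polyhedra}

Apply Proposition \ref{bn} to the image of $A$ under the homothety of ratio $1/2$ centred at the middle of the cube, and then undo the homothety. We get $\poly_d(\delta/\sigma)$ maps $f$ on cells $\C^{\{\sigma\}}$, with coordinates bounded by $5$. Fix one of them and delete the coordinates of the form $z_j=0$. As $f$ has finite fibres, the number $k$ of remaining coordinates is at most $l$. The case $k=0$ gives a constant map, so assume $k\ge1$.

Let $\C'$ be the extension of $\C$ with all $\theta_j=1/100$. For $\sigma$ below an absolute constant, $(\C')^{\{200\sigma\}}\subset\C^{\{\sigma\}}$. Apply the second part of Proposition \ref{bn} to the radii, on the bases of $\C'$. Their degrees do not depend on $\sigma$, so we can choose $\sigma^{-1}=\poly$ such that, with $z_j=e^{u_j}$,
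$$\big|\log|\rho_j^\pm(z)|-\ell_j^\pm(\operatorname{Re}u)\big|\le1/2$$
on these bases. Here $\ell_j^\pm$ is an affine function of the first $j-1$ variables, whose linear part has integer coefficients bounded by $\poly$. Put $\ell_j^-=-\infty$ for discs and punctured discs, and
$$Q_c=\{u\in\R^k:\ \ell_j^-(u)-c\le u_j\le\ell_j^+(u)+c\text{ for }j=1,\dots,k\}.$$
Then $\R_+\C\subset\exp(Q_1)$. Since $e^{5/2}<100$, induction on $j$ shows that $\operatorname{Re}u\in Q_2$ implies $\exp(u)\in\C'$. In particular $f(\exp Q_1)\subset A$. Finally, since $|\rho_j^-|<|\rho_j^+|$, the width $\ell_j^+-\ell_j^-+2$ is positive wherever the first $j-1$ conditions defining $Q_1$ hold.

\step{From polyhedra to products of annuli}

A \emph{box} is the image of a product of intervals $[0,T_j]$ under a map $t\mapsto u^0+Vt$, where $V$ is a square matrix with integer entries bounded by $\poly$. We allow $T_j=0$, and $T_j=\infty$ for a half-line.

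\begin{claim}
$Q_1$ is a union of at most $C_d$ boxes.
\end{claim}

\begin{demo}
We add the coordinates one at a time. Suppose that $(u_1,\dots,u_{j-1})$ ranges over a box with parameters $t_1,\dots,t_{j-1}$. If $\ell_j^-=-\infty$, put $u_j=\ell_j^++1-t_j$ with $t_j\ge0$.

Otherwise the width is a positive function $\mu_0+\sum_{1\le i<j}\mu_it_i$, where $\mu_1,\dots,\mu_{j-1}$ are integers bounded by $\poly$. If $\mu_i<0$ for some $i\ge1$, then $T_i<\infty$, and we replace $t_i$ by $T_i-t_i$. So we may assume that all $\mu_i\ge0$. The height $w=u_j-\ell_j^-+1$ ranges between $0$ and the width. Hence the region over our box is the union of the box given by $0\le w\le\mu_0$ and of the layers
$$w=\mu_0+\sum_{1\le i'<i}\mu_{i'}t_{i'}+\mu_it_j,\qquad0\le t_j\le t_i\le T_i,\qquad(1\le i<j).$$
If $T_i=\infty$, the domain of $(t_i,t_j)$ is the cone spanned by $(1,0)$ and $(1,1)$. If $T_i<\infty$, it is a triangle, which is the union of the three parallelograms spanned by the half-edges at its vertices. Their edges have directions $(1,0)$, $(0,1)$ or $(1,1)$. So each layer is a union of at most three boxes.
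\end{demo}

Cut each bounded interval of each box into two halves, and parametrize the second half from its far end. For the new boxes, the doubled product $\prod[0,2T_j]$ is still mapped into $Q_1$. Hence, for some integer $\kappa^{-1}=\poly$, the conditions $-\kappa\le\operatorname{Re}t_j\le2T_j+\kappa$ imply $\operatorname{Re}(u^0+Vt)\in Q_2$.

Put $x_j=e^{-t_j}$ and $a_j=e^{-T_j}$. Since $V$ has integer entries,
$$F(x)=f(\exp(u^0+Vt))$$
is a single-valued holomorphic map on $\prod_j\Omega(a_j)$, bounded by $5$. When $a_j=0$ we use Riemann's theorem to extend it across $x_j=0$. The restriction of $F$ to $\prod[a_j,1]$ has degree $\poly$ and takes its values in $\adh(A)$. The images of these $\poly$ restrictions are compact and cover $A$, so their union is $\adh(A)$.

\step{Control of the derivatives}

Choose a pair $(q_j,J_j)$ of Lemma \ref{annulus} for each $a_j$. Applying that lemma to one variable after another, we get on $\prod J_j$
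$$\big|\partial^\beta\big[F(\tau_1^{q_1},\dots,\tau_k^{q_k})\big]\big|\le5\cdot6^k\,\beta!\,(16/\kappa)^{|\beta|},\qquad|\beta|\le r.$$
Parametrize each $J_j$ affinely by $[0,1]$, add $l-k$ dummy variables, and apply Lemma \ref{linear} with $K=80\cdot6^d/\kappa$. There are at most $(3+\log_2r)^l$ choices of pairs, and the maps obtained are Nash of degree $\poly_d(\delta r)$. This proves the proposition with $l$ in place of $m$, and so proves it when $l<d$.

\step{The case $l=d$}

By Proposition \ref{cyl}, $A$ is a union of $\poly$ graphs, which have dimension less than $d$, and of bands $\{(x,y):x\in B,\ \xi(x)<y<\xi'(x)\}$. For a band, apply the previous case to the set $\{(x,\xi(x),\xi'(x)):x\in B\}\subset[0,1]^{d+1}$, which has dimension at most $d-1$. This gives the required number of maps $(\psi,\zeta,\zeta')$ on $[0,1]^{d-1}$, for either norm. The images of the maps
$$(t,v)\mapsto\big(\psi(t),(1-v)\zeta(t)+v\zeta'(t)\big),\qquad v\in[0,1],$$
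have as their union the closure of the band. These maps have norm at most $2$, so it remains to cut $[0,1]^d$ into $2^d$ equal cubes. \hfill$\square$

\section{Proof of Proposition \ref{cover}}

The proof is by induction on $n$. For $n=0$ take $H=\{1\}$. Assume the result in $\R^n$, and let $f_1,\dots,f_s$ be functions of $(x,y)\in\R^n\times\R$. Now $\poly$ stands for $\poly_n(\delta)$.

\step{Reduction to graphs}

Apply Lemma \ref{prep} to each $f_j$, and let $g_1,\dots,g_S$ be all the functions obtained, so that $S\le Ds$. Put $\eta=1/(100\delta D)$.

It is enough to cover $\R^{n+1}$ by sets which are $(\poly,25\eta)$-adapted to the functions $g_j(x)$ and $y-g_j(x)$. Indeed (\ref{eqprep}) holds for each $f_j$ on such a set. If $c\approx_{25\eta}h$ and $y-g\approx_{25\eta}h'$, then $f_j\approx_{1/\delta}h\,h'^\alpha$, because $1/(4\delta)+25\eta(1+D)\le1/\delta$. The functions $h\,h'^\alpha$ have degree $\poly$, and there are $\poly$ of them.

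For each $i$, apply the induction hypothesis to the $2S$ functions $g_j$ and $g_j-g_i$, with a degree bound $\poly$ which is at least $1/\eta$. We get a covering $\mathcal B_i$ of $\R^n$ by $(\poly,\eta)$-adapted sets $B$, with families $H_B$, and
\begin{equation}\label{base}
\#\mathcal B_i\le\poly\cdot s^nL_n(s).
\end{equation}
The sets $\{x\in B,\ y=g_i(x)\}$, $B\in\mathcal B_i$, are adapted and cover the graph of $g_i$. It remains to cover the points $p=(x,y)$ at which $\Delta(p)=\min_j|y-g_j(x)|$ is positive.

\step{Choice of the centres}

Call a pair $(i,k)$ \emph{admissible at $p$} if $|y-g_i(x)|<2\Delta(p)$ and $k=k(g_i(x),\Delta(p))$, computed for the set $G=\{g_1(x),\dots,g_S(x)\}$. Then $0\le k\le S$. Lemma \ref{kraft}, applied to a point of $G$ nearest to $y$, gives
\begin{equation}\label{mass}
\sum_{(i,k)\text{ admissible at }p}2^{-k/2}\ge\frac12.
\end{equation}

\begin{claim}\label{pairs}
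There is a set $\Pi$ of pairs which contains an admissible pair at every $p$ with $\Delta(p)>0$, and which satisfies
$$\sum_{(i,k)\in\Pi}(k+1)^{n+1}\le\poly\cdot s\,(\log\log16s)^{n+2}.$$
\end{claim}

\begin{demo}
We use the standard random rounding of a fractional covering. The number $k(g,R)$ can be computed greedily, starting from the smallest distance. Hence the set of pairs admissible at $p$ is determined by the signs at $p$ of the functions $|a|-\theta|b|$, where $\theta\in\{1,2,12\}$ and $a,b$ range over the $y-g_j$ and the $g_i-g_j$. By Corollary \ref{vectors} there are at most $T=\poly_n(\delta s)$ such sets of pairs.

Let $k_0=2\log_2(2\log4T)$. Select the pairs $(i,k)$, $0\le k\le S$, independently, with probabilities
$$\pi_k=\min(1,2^{(k_0-k)/2})=\min(1,2^{1-k/2}\log4T).$$
By (\ref{mass}), a given set of admissible pairs is missed with probability at most $1/(4T)$. So with probability at least $3/4$ none is missed. The expectation of the sum in the claim is at most
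$$S\sum_{k\ge0}\pi_k(k+1)^{n+1}\le C_nS(k_0+1)^{n+2}\le\poly\cdot s\,(\log\log16s)^{n+2}.$$
With probability at least $1/2$ the sum is at most twice its expectation. So some choice has both properties.
\end{demo}

\step{Construction of the sets}

Fix $(i,k)\in\Pi$ and $B\in\mathcal B_i$, and put $t=y-g_i(x)$. On $B$ we have
$$g_j-g_i=\lambda_jh_je^{u_j},\qquad h_j\in H_B,\quad|u_j|\le\eta.$$
For $h\in H_B$, let $\Gamma_h$ be the finite set of those $\gamma\in e^{\eta\mathbb Z}$ such that $\eta\le\gamma/|\lambda_j|\le1/\eta$ for some $j$ with $h_j=h$ and $\lambda_j\ne0$. Let $\Gamma_{h,k}$ consist of the $5\eta^{-2}(k+1)$ smallest elements of $\Gamma_h$, or of all of them if there are fewer.

Cut $B\times\R$ according to the signs of $t$ and of the functions $|t|-\gamma h(x)$, for $h\in H_B$ and $\gamma\in\Gamma_{h,k}$. By Corollary \ref{vectors} there are at most $\poly\cdot(k+1)^{n+1}$ nonempty pieces. Since $h>0$ on $B$, each piece is described by $x\in B$, the sign of $t$, and at most two of these conditions for each $h$. Its degree is therefore $\poly$, whatever the value of $k$.

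We keep the pieces which contain a point at which $(i,k)$ is admissible. By Claim \ref{pairs}, the kept pieces cover $\{\Delta>0\}$ as $(i,k)$ and $B$ vary. By (\ref{base}) and Claim \ref{pairs}, their number, together with that of the sets covering the graphs, is at most
$$\poly\cdot s^{n+1}L_n(s)(\log\log16s)^{n+2}=\poly\cdot s^{n+1}L_{n+1}(s).$$

\step{The kept pieces are adapted}

Let $X$ be a kept piece, and let $(i,k)$ be admissible at $p\in X$. The function $t$ has a constant nonzero sign on $X$.

\begin{claim}\label{all}
For every $h\in H_B$ and every $\gamma\in\Gamma_h$, the sign of $|t|-\gamma h$ is constant on $X$.
\end{claim}

\begin{demo}
Evaluate all functions at $p$, and let $\gamma\in\Gamma_h$ satisfy $\gamma h\le|t|$. By the definition of $\Gamma_h$, there is a nonzero distance $\rho=|g_j-g_i|$ with
$$|\log(\gamma h)-\log\rho|\le\log(1/\eta)+\eta\le1/\eta.$$
So $\rho\le2e^{1/\eta}\Delta$. By admissibility, the nonzero distances from $g_i$ which are at most $\Delta$ lie in $k$ intervals $[a,12a]$. Hence the numbers $\log(\gamma h)$ in question lie in a union of $k+1$ intervals of length at most $4/\eta$. They are $\eta$-separated, so there are fewer than $5\eta^{-2}(k+1)$ of them.

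Thus $\Gamma_{h,k}$ contains all these $\gamma$, and also the next element $\gamma'$ of $\Gamma_h$ if there is one. For them the sign is constant by construction. For $\gamma>\gamma'$ we have $|t|<\gamma'h<\gamma h$ on $X$.
\end{demo}

We show that $X$ is $(\poly,25\eta)$-adapted, with the family $H_B\cup\{|t|\}$. The functions $g_j$ are dealt with by the choice of $B$. If $\lambda_j=0$, then $y-g_j=t$. Otherwise put
$$\tau=\frac{|t|}{|\lambda_j|h_j},\qquad v=\frac{g_j-g_i}{t}.$$
The sign of $v$ is constant on $X$, $|v|=e^{u_j}/\tau$, and
$$y-g_j=t(1-v)=(g_i-g_j)(1-1/v).$$
By Claim \ref{all}, $\tau$ has a constant position with respect to a geometric progression of ratio $e^\eta$, whose first term is at most $2\eta$ and whose last term is at least $1/(2\eta)$. So one of the following cases holds throughout $X$ :
\begin{itemize}
\item $\tau\le2\eta$. Then $|1/v|\le3\eta$, and $y-g_j\approx_{5\eta}h_j$.
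\item $\tau\ge1/(2\eta)$. Then $|v|\le3\eta$, and $y-g_j\approx_{4\eta}|t|$.
\item $\log\tau$ varies by at most $\eta$. Then $|v-v(p)|\le4\eta|v(p)|$. Admissibility gives $|1-v(p)|\ge\Delta(p)/|t(p)|>1/2$, hence $|v(p)|\le3|1-v(p)|$. So $|v-v(p)|\le12\eta|1-v(p)|$, and $y-g_j\approx_{24\eta}|t|$.
\end{itemize}
This completes the induction. \hfill$\square$

\end{document}
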